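# The pseudo-Riemannian Lichnerowicz conjecture for compact homogeneous spaces

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that a compact pseudo-Riemannian manifold of dimension at least three with a transitive essential group of conformal transformations is conformally flat. The signature and the group are arbitrary. We also classify these manifolds globally. They form five families, indexed by the associative real composition algebras. The proofs do not use the classification of simple Lie algebras.

## 1. Introduction

A group of conformal transformations of a pseudo-Riemannian manifold $(M,g)$ is *essential* if it preserves no metric in the conformal class $[g]$. Ferrand [Fe] and Obata [Ob] proved Lichnerowicz's conjecture that the round sphere is the only compact Riemannian manifold with an essential conformal group. D'Ambra and Gromov [DG] asked whether, in any signature, a compact manifold with an essential conformal group is conformally flat. Frances [Fr] found counterexamples in all signatures $(p,q)$ with $p,q\ge2$.

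We settle the homogeneous form of the conjecture, in which the group is also assumed to be transitive.

### Previous results

The homogeneous conjecture is the subject of a series of papers by Belraouti, Deffaf, Raffed and Zeghib. To my knowledge, the best results in arbitrary signature are the following.

- The conjecture holds if the noncompact semisimple part of the group is locally isomorphic to $SO(1,k)$ [BDRZ1].
- It holds if the group is semisimple, and consequently if $M$ is simply connected [BDZ]. That proof uses the classification of real simple Lie algebras, and its authors remark that it is unclear how to avoid this.
- The holomorphic analogue holds for complex semisimple groups [BDRZ2].

In Lorentzian signature, homogeneous spaces of simple groups are treated in [Ba]. General homogeneous and locally homogeneous Lorentzian spaces are studied by means of plane waves in [AG, L1, L2].

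### New results

**Theorem A.** *Let $(M,g)$ be a compact connected pseudo-Riemannian manifold of dimension $n\ge3$. If a Lie group acts on $M$ conformally, transitively and essentially, then $M$ is conformally flat.*

To state the classification, let $\mathbb T$ be a real vector space with a scalar product of signature $(p+1,q+1)$, where $p+q=n$. The space $\mathrm{Ein}^{p,q}$ of null lines in $\mathbb T$ is the flat conformal model. Its conformal group is $PO(\mathbb T)$.

Let $\mathbb A$ be one of the algebras $\mathbb R,\ \mathbb C,\ \mathbb H,\ \mathbb R\oplus\mathbb R,\ M_2(\mathbb R)$, with its standard conjugation $a\mapsto\bar a$. In the last two cases this is the exchange of factors and the adjugate. Suppose that $\mathbb A$ is a unital subalgebra of $\operatorname{End}\mathbb T$ and that $\bar a$ is the adjoint of $a$. Put
$$\Omega_{\mathbb A}=\{[w]\in \mathrm{Ein}^{p,q}: aw\ne0\text{ for all }a\in\mathbb A\setminus\{0\}\},\qquad U_{\mathbb A}=\{a:\bar aa=1\}/\{\pm1\}.$$
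The possibilities are as follows. In the last row $\sigma$ is a symplectic form.

| $\mathbb A$ | $\mathbb T$ | $\Omega_{\mathbb A}$ | $U_{\mathbb A}$ |
|---|---|---|---|
| $\mathbb R$ | $\mathbb R^{p+1,q+1}$ | $\mathrm{Ein}^{p,q}$ | $1$ |
| $\mathbb C$ | $\mathbb C^{r,s}$, $r,s\ge1$, $r+s\ge3$ | $\mathrm{Ein}^{2r-1,2s-1}$ | $U(1)/\pm1$ |
| $\mathbb H$ | $\mathbb H^{r,s}$, $r,s\ge1$ | $\mathrm{Ein}^{4r-1,4s-1}$ | $SO(3)$ |
| $\mathbb R\oplus\mathbb R$ | $\mathbb R^m\oplus\mathbb R^{m*}$ with form $\xi(x)$, $m\ge3$ | $\{[x,\xi]:\xi(x)=0,\ x\ne0,\ \xi\ne0\}$ | $\mathbb R_{>0}$ |
| $M_2(\mathbb R)$ | $\mathbb R^{2m}\oplus\mathbb R^{2m}$ with form $\sigma(x,y)$, $m\ge2$ | $\{[x,y]:\sigma(x,y)=0,\ x\wedge y\ne0\}$ | $PSL_2(\mathbb R)$ |

Let $\widetilde\Omega_{\mathbb A}$ be the universal cover of $\Omega_{\mathbb A}$. Let $\widetilde U_{\mathbb A}$ be the Lie group of all lifts to $\widetilde\Omega_{\mathbb A}$ of elements of $U_{\mathbb A}$.

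**Theorem B.** *A compact connected pseudo-Riemannian manifold of dimension at least three has a transitive essential conformal group if and only if it is conformally diffeomorphic to $\Gamma\backslash\widetilde\Omega_{\mathbb A}$, for some entry of the table and some discrete cocompact subgroup $\Gamma\subset\widetilde U_{\mathbb A}$.*

Outside split signature the list is very short.

**Corollary 1.** *The manifolds of Theorem B in the following signatures are exactly these.*

1. *For $2\le p<q$: the quotients $\Gamma\backslash(S^p\times S^q)$, where $\Gamma$ is a finite group of real, complex or quaternionic unit scalars acting diagonally. Complex scalars require $p,q$ odd. Quaternionic scalars require $p\equiv q\equiv3 \pmod 4$.*
2. *In Lorentzian signature: the quotients of $(\mathbb R\times S^{n-1},-dt^2+g_{S^{n-1}})$ by $(t,\zeta)\mapsto(t+\tau,e^{i\tau}\zeta)$. Here $\tau>0$ is arbitrary if $n$ is even, and is a multiple of $\pi$ if $n$ is odd.*

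Theorem A rests on a local result that needs neither compactness nor homogeneity.

**Theorem C.** *Let $(M,g)$ be a smooth pseudo-Riemannian manifold of dimension at least three. Suppose that a Lie algebra of conformal vector fields isomorphic to $\mathfrak{sl}_2(\mathbb R)$ spans a one-dimensional subspace of $T_xM$. Then the curvature of the normal conformal Cartan connection vanishes to infinite order at $x$. In particular, if $(M,g)$ is connected and real-analytic, it is conformally flat.*

In Lorentzian signature, Pecastaing [Pe] obtained a conformally flat neighbourhood of such an orbit. Theorem C applies in every signature, and it extends Theorem A to some intransitive actions.

**Corollary 2.** *Let a connected Lie group act conformally on a connected real-analytic pseudo-Riemannian manifold $M$ of dimension at least three. Suppose it has a compact orbit on which the metric is nondegenerate and the induced action is essential. Then $M$ is conformally flat.*

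### Method and credit

A related method appears in Gregorovič and Zalabová [GZ, §§2–4]. They encode a homogeneous parabolic geometry by a linear map $\alpha$ from its symmetry algebra to the model algebra. They use the Jordan decomposition to extract a semisimple symmetry fixing a point, and then compare its eigenvalues with those on the curvature.

We follow them in using $\alpha$ and comparing eigenvalues. Compactness and a fixed point lemma lead to a semisimple isotropy element $h$. Its eigenvalues alone need not exclude all curvature. However, $h$ belongs to an $\mathfrak{sl}_2$-triple on which $\alpha$ is a homomorphism. This makes the curvature a sum of highest weight vectors of negative weight, so it is zero.

That last step is a real infinitesimal version of the rational curve arguments of Ye [Ye], Belgun [Be] and Biswas–McKay [BM]. Section 3 adapts arguments from [BN], [BDRZ1, §3] and [BDZ, §4], and is proved here in full. The last two rows of the table are real forms of examples in [BDRZ2].

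Throughout, a *triple* $(e,h,f)$ consists of nonzero elements satisfying $[h,e]=2e$, $[h,f]=-2f$ and $[e,f]=h$. Vector fields are given the negative of the usual bracket, so that a left action induces a homomorphism of Lie algebras.

## 2. Proof of Theorem C

Fix a nonzero null vector $v\in\mathbb T$. Let $\mathfrak o=\mathfrak{so}(\mathbb T)$, let $P\subset PO(\mathbb T)$ be the stabilizer of $[v]$, and put $T=\mathfrak o/\mathfrak p$.

We use the following standard facts [ČS, §§1.5–1.6]. The conformal structure determines a principal $P$-bundle $\mathcal G\to M$ with a normal Cartan connection $\omega$, and $TM=\mathcal G\times_PT$. The curvature $\kappa$ is a section of
$$\mathcal V=\mathcal G\times_P\operatorname{Hom}(\Lambda^2T,\mathfrak o).$$
It is invariant under local conformal maps. It vanishes identically if and only if $M$ is conformally flat.

Every conformal vector field $X$ lifts to a $P$-invariant field $\hat X$ on $\mathcal G$ preserving $\omega$. Fix $u\in\mathcal G$ over $x$ and set $\alpha(X)=\omega_u(\hat X)$. Then $\alpha(X)+\mathfrak p$ represents $X(x)$, and
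$$\kappa_u(\alpha X+\mathfrak p,\alpha Y+\mathfrak p)=[\alpha X,\alpha Y]-\alpha[X,Y].\tag{1}$$
If $X(x)=0$, the lifted flow sends $u$ to $u\exp(t\alpha(X))$.

**Step 1: a representation of $\mathfrak{sl}_2$.** The fields in the given copy of $\mathfrak{sl}_2(\mathbb R)$ that vanish at $x$ form a two-dimensional subalgebra $\mathfrak b$. Choose a triple with $\mathfrak b=\langle h,e\rangle$.

The image of $\mathfrak{sl}_2$ in $T$ is a line, and $\kappa_u$ is alternating. By (1), $\alpha$ restricts to a homomorphism $\mathfrak{sl}_2\to\mathfrak o$. Thus $\mathbb T$ and $\mathfrak o$ are $\mathfrak{sl}_2$-modules, and $T$ is a $\mathfrak b$-module. The line $\mathbb Rv$ is preserved by $\mathfrak b$ but not by $f$. Hence
$$ev=0,\qquad hv=mv\quad\text{for an integer }m\ge1.$$

**Step 2: a vanishing principle.** For a $\mathfrak b$-module $E$, let $E[j]$ be the same space with $e$ acting as before and $h$ acting by $h+j$. If $E$ is a finite-dimensional $\mathfrak{sl}_2$-module, then
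$$\operatorname{Hom}_{\mathfrak b}(E[-j],\mathfrak o)=0\qquad\text{for }j>0.\tag{2}$$
Indeed, such a homomorphism is a vector of weight $-j$ in the $\mathfrak{sl}_2$-module $E^*\otimes\mathfrak o$, and it is killed by $e$. In a finite-dimensional module, all weights on $\ker e$ are nonnegative.

**Step 3: the module $T$.** The map $Y\mapsto Yv$ induces a linear isomorphism $T\to v^\perp/\mathbb Rv$. Since $[h,Y]v=(h-m)Yv$ and $[e,Y]v=eYv$, we get
$$T\cong(v^\perp/\mathbb Rv)[-m].$$

Let $V\subset\mathbb T$ be the irreducible submodule generated by $v$. It has dimension $m+1$. Choose an $\mathfrak{sl}_2$-invariant complement $V'$ to $V^\perp$. The scalar product identifies $V'$ with $V^*$, and
$$v^\perp=V^\perp\oplus(V'\cap v^\perp).$$
The second summand is the sum of the weight spaces of $V'$ of weights $m,m-2,\dots,2-m$. As a $\mathfrak b$-module it is $F[1]$, where $F$ is the irreducible $\mathfrak{sl}_2$-module of dimension $m$. So $T$ is a quotient of
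$$D=V^\perp[-m]\oplus F[1-m].$$

Both shifts in $D$ are nonpositive. Moreover,
$$\Lambda^2D=(\Lambda^2V^\perp)[-2m]\ \oplus\ (V^\perp\otimes F)[1-2m]\ \oplus\ (\Lambda^2F)[2-2m].$$
If $m\ge2$, all three shifts are negative. If $m=1$, the first two are negative and $\Lambda^2F=0$. Thus for every $k\ge0$, the module $S^kD\otimes\Lambda^2D$ is a direct sum of modules $E[-j]$ as in (2). It follows that
$$\operatorname{Hom}_{\mathfrak b}(S^kT\otimes\Lambda^2T,\mathfrak o)=0\qquad(k\ge0).\tag{3}$$

**Step 4: conclusion.** Suppose $\kappa$ has finite order of vanishing $k\ge0$ at $x$. Its leading Taylor term is a well-defined nonzero element of $S^kT_x^*M\otimes\mathcal V_x$, invariant under the flows of $h$ and $e$. In the frame $u$, it is a nonzero $\mathfrak b$-equivariant map $S^kT\otimes\Lambda^2T\to\mathfrak o$. This contradicts (3). If the metric is analytic, so is $\kappa$, which gives the last assertion. ∎

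## 3. Proof of Theorem A

In this section $M$ is a compact connected pseudo-Riemannian manifold of any positive dimension. A Lie group $G$ acts on it conformally, transitively and essentially. The action need not be faithful.

**Proposition 3.1.** *There are a point $x\in M$ and a triple $(e,h,f)$ in $\mathfrak g$ such that $e$ and $h$ vanish at $x$ and $f$ does not.*

We may assume that $G$ is connected. Indeed, $G^0$ is transitive. If it preserved a metric in $[g]$, that metric would be unique up to a constant factor. Each element of $G$ would multiply it by a constant, and comparing total volumes shows that the constant is $1$.

### 3.1. The choice of a point

Take a Levi decomposition
$$\mathfrak g=(\mathfrak s\oplus\mathfrak k)\ltimes\mathfrak r,$$
where $\mathfrak r$ is the radical, $\mathfrak k$ is compact semisimple, and $\mathfrak s$ is semisimple without compact factors. Let $\mathfrak a\subset\mathfrak s$ be a Cartan subspace. Choose positive restricted roots, and let $\mathfrak n$ be the sum of their root spaces.

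Write $h_\beta\in\mathfrak a$ for the coroot of a restricted root $\beta$. Every nonzero $f\in\mathfrak s_{-\beta}$ belongs to a triple $(e,h_\beta,f)$ with $e\in\mathfrak s_\beta$ [Kn, Prop. 6.52].

The ideal $\mathfrak u=[\mathfrak g,\mathfrak r]$ acts trivially on every irreducible finite-dimensional $\mathfrak g$-module [Bo, Ch. I, §5.3]. Using a composition series, we see that
$$\mathfrak t=\mathfrak a+\mathfrak n+\mathfrak u$$
is triangularizable over $\mathbb R$ in every finite-dimensional real $\mathfrak g$-module.

The next lemma is the well-known real form of Borel's fixed point theorem.

**Lemma 3.2.** *Let $\mathfrak t$ be a Lie algebra of real upper triangular $N\times N$ matrices. Every nonempty compact subset $C\subset\mathbb P(\mathbb R^N)$ invariant under $\exp\mathfrak t$ contains a fixed point.*

*Proof.* Write $\mathfrak t=\mathfrak t'\oplus\mathbb RX$ with $\mathfrak t'$ an ideal. By induction, the set $C'$ of $\mathfrak t'$-fixed points in $C$ is nonempty. It is compact and invariant under $\exp(tX)$.

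Let $X=X_s+X_n$ be the Jordan decomposition. Take $[w]\in C'$ and write $w=\sum w_\lambda$ in eigenvectors of $X_s$. All eigenvalues are real. Choose $\lambda$ maximal with $w_\lambda\ne0$, and then $k$ maximal with $X_n^kw_\lambda\ne0$. As $t\to+\infty$, the point $[\exp(tX)w]$ tends to $[X_n^kw_\lambda]$. This limit lies in $C'$ and is fixed by $X$. ∎

For $y\in M$, define a symmetric form on $\mathfrak g$ by
$$b_y(X,Y)=g_y(X(y),Y(y)).$$
The map $y\mapsto[b_y]\in\mathbb P(S^2\mathfrak g^*)$ is $G$-equivariant and has compact image. By Lemma 3.2 there is a point $x$ for which $[b_x]$ is fixed by $\mathfrak t$. Put $b=b_x$.

Let $H$ be the stabilizer of $x$ and $L$ the stabilizer of $[b]$. Then $H\subset L$. The kernel of $b$ is $\mathfrak h$, so $L$ normalizes $\mathfrak h$. Thus
$$\mathfrak t+\mathfrak h\subset\mathfrak l,\qquad[\mathfrak l,\mathfrak h]\subset\mathfrak h.\tag{4}$$
There is a linear form $\delta$ on $\mathfrak l$ with $X\cdot b=\delta(X)b$. Explicitly,
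$$b([X,Y],Z)+b(Y,[X,Z])=-\delta(X)\,b(Y,Z)\qquad(X\in\mathfrak l,\ Y,Z\in\mathfrak g).\tag{5}$$
It vanishes on $\mathfrak n$, which acts nilpotently.

For a positive root $\beta$, the form $b$ is therefore a highest weight vector for each of the triples $(e,h_\beta,f)$. By $\mathfrak{sl}_2$-theory,
$$\delta(h_\beta)\ge0,\qquad
\begin{cases}\mathfrak s_{-\beta}\subset\mathfrak l&\text{if }\delta(h_\beta)=0,\\
\mathfrak s_{-\beta}\cap\mathfrak l=0&\text{if }\delta(h_\beta)>0.\end{cases}\tag{6}$$

### 3.2. A semisimple element of the isotropy

**Lemma 3.3.** *The restriction of $\delta$ to $\mathfrak a$ is nonzero, and $b(\mathfrak l,\mathfrak l)=0$.*

*Proof.* Suppose $\delta|_{\mathfrak a}=0$. This includes the case $\mathfrak s=0$. The restricted root spaces generate $\mathfrak s$, so (4) and (6) show that $\mathfrak l$ contains the ideal $\mathfrak s+\mathfrak u$. The quotient of $\mathfrak g$ by this ideal is the direct sum of $\mathfrak k$ and an abelian algebra. The connected group $G$ acts on this quotient through a compact group. Hence
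$$|\det\operatorname{Ad}(\gamma)_{\mathfrak g/\mathfrak l}|=1\qquad(\gamma\in H).$$

The group $H^0$ is normal in $L$, and $L/H$ is closed in the compact space $G/H$. So $H/H^0$ is a discrete cocompact subgroup of $L/H^0$. A Lie group with such a subgroup is unimodular, and therefore
$$|\det\operatorname{Ad}(\gamma)_{\mathfrak l/\mathfrak h}|=1\qquad(\gamma\in H).$$

Thus $H$ acts on $T_xM=\mathfrak g/\mathfrak h$ by conformal maps of determinant $\pm1$. These preserve $g_x$. Then $g_x$ extends to a $G$-invariant metric in $[g]$, contrary to essentiality.

For the second assertion, put $X=Y=Z\in\mathfrak l$ in (5). This gives $\delta(X)b(X,X)=0$. Since $\delta\ne0$, the quadratic form $b(X,X)$ vanishes on a dense subset of $\mathfrak l$, hence on all of $\mathfrak l$. ∎

We also write $\delta$ for its restriction to $\mathfrak a$.

**Lemma 3.4.** *If $\delta$ is not a restricted root of $\mathfrak s$, then $\mathfrak a\subset\mathfrak h$. If it is a restricted root, then it is positive and $h_\delta\in\mathfrak h$.*

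*Proof.* Decompose $\mathfrak g=\bigoplus\mathfrak g_\mu$ into $\mathfrak a$-weight spaces. By (5),
$$b(\mathfrak g_\mu,\mathfrak g_\nu)=0\quad\text{unless }\mu+\nu=-\delta.\tag{7}$$
For $\mu\ne0$ we have $\mathfrak g_\mu=\mathfrak s_\mu\oplus\mathfrak r_\mu$ and $\mathfrak r_\mu=[\mathfrak a,\mathfrak r_\mu]\subset\mathfrak u\subset\mathfrak l$. Lemma 3.3 gives $b(\mathfrak a,\mathfrak r_{-\delta})=0$. Since $\mathfrak h=\ker b$, an element $A\in\mathfrak a$ therefore lies in $\mathfrak h$ exactly when $b(A,\mathfrak s_{-\delta})=0$. This proves the first assertion.

If $\delta$ is a root, it is positive by (6), because $\delta(h_\delta)=2$. Given a nonzero $f\in\mathfrak s_{-\delta}$, choose $e\in\mathfrak s_\delta$ with $[e,f]=h_\delta$. Equation (5) with $X=e$ and $Y=Z=f$ gives $2b(h_\delta,f)=0$. Hence $h_\delta\in\mathfrak h$. ∎

*Proof of Proposition 3.1.* If $\delta$ is a root, put $\beta=\delta$. Otherwise let $\beta$ be any positive root with $\delta(h_\beta)>0$. One exists by (6) and Lemma 3.3, since the coroots span $\mathfrak a$.

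Take a triple $(e,h_\beta,f)$ with $e\in\mathfrak s_\beta$ and $f\in\mathfrak s_{-\beta}$. Lemma 3.4 gives $h_\beta\in\mathfrak h$. By (4), $2e=[h_\beta,e]\in[\mathfrak h,\mathfrak l]\subset\mathfrak h$. By (6), $f\notin\mathfrak l$, so $f\notin\mathfrak h$. ∎

*Proof of Theorem A.* By Proposition 3.1 and Theorem C, the curvature $\kappa$ vanishes at one point. By homogeneity it vanishes everywhere. ∎

*Proof of Corollary 2.* Apply Proposition 3.1 to the compact orbit. Then apply Theorem C to the resulting triple of conformal vector fields on $M$. ∎

## 4. The noncompact Levi factor is transitive

We keep the notation of Section 3 and assume $n\ge3$. Let $S\subset G$ be the connected subgroup with Lie algebra $\mathfrak s$.

**Proposition 4.1.** *The group $S$ acts transitively on $M$.*

The proof uses Theorem A. By that theorem and Liouville's theorem, there are a conformal local diffeomorphism and a homomorphism
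$$\operatorname{dev}:\widetilde M\to\mathrm{Ein}^{p,q},\qquad\rho:\operatorname{Conf}(\widetilde M)\to PO(\mathbb T)$$
such that $\operatorname{dev}\circ\phi=\rho(\phi)\circ\operatorname{dev}$. The universal cover of $G$ acts on $\widetilde M$ and commutes with the deck group. Through $\rho$, the space $\mathbb T$ becomes an orthogonal $\mathfrak g$-module.

Let $[v]$ be the developed image of a lift of $x$. Then $\mathfrak h=\{X:Xv\in\mathbb Rv\}$ and $\mathfrak gv+\mathbb Rv=v^\perp$. Also $b(X,Y)$ is a fixed nonzero multiple of $\langle Xv,Yv\rangle$.

Let $z\in\mathfrak a$ be the multiple of the Killing dual of $\delta$ that satisfies $\delta(z)=2$. If $\delta$ is a root, then $z=h_\delta$. In either case $z\in\mathfrak h$ by Lemma 3.4, so $zv=cv$ for some $c$. As $z$ is skew-adjoint,
$$\langle[z,X]v,Yv\rangle+\langle Xv,[z,Y]v\rangle=-2c\langle Xv,Yv\rangle.$$
Comparison with (5) gives $c=1$. Thus
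$$zv=v,\qquad\mathfrak gv=v^\perp.\tag{8}$$

**Lemma 4.2.** *We have $\mathfrak sv=v^\perp$. Equivalently, $\mathfrak g=\mathfrak s+\mathfrak h$.*

*Proof.* The two statements are equivalent by (8).

*Case 1: $\delta$ is not a root.* Then $\mathfrak a\subset\mathfrak h$. By (4), $\mathfrak r_\mu=[\mathfrak a,\mathfrak r_\mu]\subset\mathfrak h$ for every $\mu\ne0$. In particular $\mathfrak g_{-\delta}=\mathfrak r_{-\delta}\subset\mathfrak h$. Now (7) gives $\mathfrak g_0\subset\ker b=\mathfrak h$. Hence $\mathfrak k+\mathfrak r\subset\mathfrak h$, as required.

*Case 2: $\delta$ is a root.* Fix a triple $(e,z,f)$ in $\mathfrak s$. Denote eigenspaces of $z$ by superscripts. All eigenvalues are integers.

By (6), $\mathfrak s^i\subset\mathfrak n$ for $i>0$. Also $\mathfrak r^i\subset\mathfrak u$ for $i\ne0$. All these spaces therefore lie in $[z,\mathfrak l]\subset\mathfrak h$. Since $\mathfrak k\subset\mathfrak g^0$, equation (8) yields
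$$v^\perp=\mathfrak g^0v+\sum_{i<0}\mathfrak s^iv.$$
So the eigenvalues of $z$ on $v^\perp$ are at most $1$. On $\mathbb T/v^\perp$ the eigenvalue is $-1$. By symmetry of the spectrum, and then by comparing eigenspaces,
$$\mathbb T=\mathbb T^1\oplus\mathbb T^0\oplus\mathbb T^{-1},\qquad
\mathbb T^0=\mathfrak s^{-1}v,\qquad
\mathbb T^{-1}\cap v^\perp=\mathfrak s^{-2}v.\tag{9}$$
The scalar product is nondegenerate on $\mathbb T^0$, and it pairs $\mathbb T^1$ perfectly with $\mathbb T^{-1}$.

It remains to show that $\mathfrak s^0v=\mathbb T^1$. Suppose not. Then some nonzero $w\in\mathbb T^{-1}$ is orthogonal to $\mathfrak s^0v$. Let $i\in\{1,2\}$, $X\in\mathfrak s^i$ and $Y\in\mathfrak s^{-i}$. Since $Xv=0$,
$$\langle Xw,Yv\rangle=-\langle w,[X,Y]v\rangle=0.$$
With (9), this gives
$$\mathfrak s^1w=0,\qquad\mathfrak s^2w\subset\mathbb Rv.$$
In particular $ew\in\mathbb Rv$. The maps $e:\mathbb T^{-1}\to\mathbb T^1$ and $f:\mathbb T^1\to\mathbb T^{-1}$ are mutually inverse. After rescaling $w$, we therefore have $w=fv$.

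By $\mathfrak{sl}_2$-theory, $\mathfrak s^{-1}=[f,\mathfrak s^1]$ and $\mathfrak s^{-2}=[f,[f,\mathfrak s^2]]$. Using $f^2v=0$, we compute
$$[f,X]v=-Xw=0\quad(X\in\mathfrak s^1),\qquad
[f,[f,X]]v=-2fXw\in\mathbb Rw\quad(X\in\mathfrak s^2).$$
By (9), $\mathbb T^0=0$ and $\dim\mathbb T^{-1}\le2$. Thus $n+2=\dim\mathbb T\le4$, which contradicts $n\ge3$. ∎

*Proof of Proposition 4.1.* By Lemma 4.2, the orbit $S[b]$ is open in the connected space $G[b]\cong G/L$. The image of $S$ in $GL(S^2\mathfrak g^*)$ is a connected linear semisimple group, so it has an Iwasawa decomposition $KAN$ with $K$ compact. Since $AN$ fixes $[b]$, the orbit $S[b]$ is compact. Hence $G=S\cdot L$.

It follows that every $S$-orbit in $M$ meets $Lx$. At every point of $Lx$ the isotropy algebra is $\mathfrak h$, because $L$ normalizes $\mathfrak h$. By Lemma 4.2, every $S$-orbit is therefore open. As $M$ is connected, there is only one orbit. ∎

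## 5. Proof of Theorem B

### 5.1. The models

We first check that the table is complete.

- For $\mathbb C$ and $\mathbb H$, the scalar product is the real part of a Hermitian form.
- For $\mathbb R\oplus\mathbb R$, the images of the two primitive idempotents are complementary and totally isotropic, so they are dual to each other.
- For $M_2(\mathbb R)$, write $\mathbb T=E\otimes\mathbb R^2$. The scalar product is $SL_2(\mathbb R)$-invariant, so it is the tensor product of a symplectic form on $E$ with the determinant form.

The restrictions on $r,s,m$ say that $\mathbb T$ is indefinite and $\dim\mathbb T\ge5$.

In each row, $\Omega_{\mathbb A}\to B=U_{\mathbb A}\backslash\Omega_{\mathbb A}$ is a principal bundle over a compact manifold. In the first three rows, $B$ is the space of null $\mathbb A$-lines. In the fourth, it is the space of orthonormal pairs in $\mathbb R^m$ modulo a common sign. In the fifth, it is the Grassmannian of oriented $\sigma$-isotropic planes.

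By Witt's theorem and elementary linear algebra, the connected groups
$$SO^0(p+1,q+1),\quad U(r,s),\quad Sp(r,s),\quad SL_m(\mathbb R),\quad Sp_{2m}(\mathbb R)$$
act transitively on the respective spaces $\Omega_{\mathbb A}$. They commute with $U_{\mathbb A}$. In particular $\Omega_{\mathbb A}$ is connected, and $\widetilde\Omega_{\mathbb A}\to B$ is a principal $\widetilde U_{\mathbb A}$-bundle.

Each of these groups contains a diagonal one-parameter subgroup that multiplies some vector $w$, with $[w]\in\Omega_{\mathbb A}$, by $e^t$. This subgroup fixes $[w]$ and multiplies the metric at that point by $e^{-2t}$.

Now let $\Gamma\subset\widetilde U_{\mathbb A}$ be discrete and cocompact. Then $\Gamma\backslash\widetilde\Omega_{\mathbb A}$ is a compact conformal manifold. The universal cover of the transitive group above acts on $\widetilde\Omega_{\mathbb A}$. It commutes with $\widetilde U_{\mathbb A}$, because its generating vector fields are $\widetilde U_{\mathbb A}$-invariant. It therefore acts transitively on the quotient. The one-parameter subgroup still has a fixed point at which it rescales the metric, so the action is essential.

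This proves the "if" part of Theorem B.

### 5.2. The commutant

Conversely, let $M$ be as in Theorem A, and keep the notation of Section 4. Define
$$\mathbb A=\operatorname{End}_{\mathfrak s}(\mathbb T).$$
This algebra is semisimple, by complete reducibility. It is stable under the adjoint $a\mapsto a^*$.

Let $S'\subset O(\mathbb T)$ be the connected subgroup generated by the image of $\mathfrak s$. By Lemma 4.2, the orbit $S'v$ is open in the real null cone. It is therefore Zariski dense in the complex null cone, which is an irreducible quadric. So $S'v$ spans $\mathbb T$, and every quadratic form vanishing on $S'v$ is a multiple of $\langle w,w\rangle$.

**Lemma 5.1.** *The algebra $\mathbb A$ is one of $\mathbb R,\ \mathbb C,\ \mathbb H,\ \mathbb R\oplus\mathbb R,\ M_2(\mathbb R)$, and $a^*=\bar a$. Moreover, $\operatorname{dev}(\widetilde M)\subset\Omega_{\mathbb A}$.*

*Proof.* Let $a\in\mathbb A$ be self-adjoint. The quadratic form $\langle aw,w\rangle$ is $S'$-invariant. By (8),
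$$2\langle av,v\rangle=\langle azv,v\rangle+\langle av,zv\rangle=0.$$
So this form vanishes on $S'v$, and $a$ is a real scalar.

Consequently, for every $a\in\mathbb A$, both $a+a^*$ and $N(a)=a^*a$ are real scalars. The quadratic form $N$ is multiplicative. Its polar form is
$$a^*c+c^*a=\frac{2}{\dim\mathbb T}\operatorname{tr}(a^*c).$$
This is nondegenerate, because the trace form of a semisimple real matrix algebra is nondegenerate.

Thus $(\mathbb A,N)$ is an associative real composition algebra, and $*$ is its standard conjugation. By Hurwitz's theorem [SV, Ch. 1], the five listed algebras are the only associative real composition algebras.

If $a\in\mathbb A$ kills one vector of $S'v$, it kills all of $S'v$, so $a=0$. Hence $S'[v]\subset\Omega_{\mathbb A}$. By Proposition 4.1, $\operatorname{dev}(\widetilde M)=S'[v]$. ∎

### 5.3. Completeness

Let $\Gamma$ be the deck group of $\widetilde M\to M$, and let $\gamma\in\Gamma$. It preserves the lifted vector fields of $\mathfrak s$. Hence a representative $a\in O(\mathbb T)$ of $\rho(\gamma)$ commutes with $\mathfrak s$. So $a\in\mathbb A$ and $\bar aa=1$. This shows that
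$$\rho(\Gamma)\subset U_{\mathbb A}.$$

The group $U_{\mathbb A}$ acts properly on $\Omega_{\mathbb A}$, so it preserves an auxiliary Riemannian metric. The pullback of this metric by $\operatorname{dev}$ descends to the compact manifold $M$, and is therefore complete. A local isometry from a complete Riemannian manifold to a connected one is a covering. Thus $\operatorname{dev}$ identifies $\widetilde M$ conformally with $\widetilde\Omega_{\mathbb A}$, and it identifies $\Gamma$ with a subgroup of $\widetilde U_{\mathbb A}$.

This subgroup is discrete, because it acts properly discontinuously. It is cocompact, because $\Gamma\backslash\widetilde U_{\mathbb A}$ is a fibre of $M\to B$. This completes the proof of Theorem B. ∎

*Proof of Corollary 1.* The last two rows of the table have split signature, so they do not occur.

If $p,q\ge2$, the first three rows have $\widetilde\Omega_{\mathbb A}=S^p\times S^q$. The group $\widetilde U_{\mathbb A}$ is then $\{\pm1\}$, $U(1)$ or $Sp(1)$, and its discrete subgroups are its finite subgroups.

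In Lorentzian signature only the first two rows occur, and the second requires $n$ to be even. The universal covering map is
$$\mathbb R\times S^{n-1}\to\mathrm{Ein}^{1,n-1},\qquad(t,\zeta)\mapsto[e^{it},\zeta].$$
The group $\widetilde U_{\mathbb A}$ consists of the maps $(t,\zeta)\mapsto(t+\tau,e^{i\tau}\zeta)$, with $\tau\in\pi\mathbb Z$ for $\mathbb A=\mathbb R$ and $\tau\in\mathbb R$ for $\mathbb A=\mathbb C$. Its discrete cocompact subgroups are its nontrivial cyclic subgroups. ∎
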